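\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cons}[thm]{Construction}
\newtheorem{art}[thm]{}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Envelopes of holomorphy in non-archimedean geometry}
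\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the envelope of holomorphy of a Riemann domain over a smooth
non-archimedean Stein space, and we show that it is a Stein Riemann domain.
There is no restriction on the characteristic or on the residue
characteristic. As an application, we obtain the theorem of Cartan and
Thullen for Berkovich spaces: the domains of holomorphy are exactly the Stein
open subsets.

The main tool is a continuity theorem for limits of normalized logarithms of
polynomials of growing degree.
\bigskip

MSC: Primary 32P05; Secondary 14G22, 32D05, 32D10, 32E10.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hartogs discovered domains in $\C^2$ from which all holomorphic functions
continue to a larger domain. Two classical theorems describe this phenomenon.
Cartan and Thullen \cite{CT} proved that the domains for which it does not
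occur, the domains of holomorphy, are the holomorphically convex ones. By the
work of Oka \cite{Oka}, every Riemann domain over $\C^n$ has a Stein envelope
of holomorphy to which all its functions continue. Rossi \cite{Ros} extended
this to domains over Stein manifolds and identified the envelope with the
spectrum of the algebra of functions. Bishop \cite{Bis} gave a direct approach
to this spectrum.

Simultaneous continuation also occurs over a non-archimedean field.
Bartenwerfer \cite{Bar71} and L\"utkebohmert \cite{Lut76} proved extension
theorems for Hartogs figures and related configurations. To our knowledge, it
has remained open whether a general open subset of the Berkovich affine space
has an envelope of holomorphy, and whether a domain of holomorphy is Stein. We
answer both questions positively.

\subsection{Non-archimedean Stein spaces}\label{intro: Stein}

Let $K$ be a field which is complete for a non-trivial ultrametric absolute
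value. We call a $K$-analytic space without boundary \emph{Stein} if it is
$\sigma$-compact, holomorphically separable and holomorphically convex.
Maculan and Poineau \cite{MP} proved that this is equivalent to the existence
of an exhaustion by affinoid domains with dense restriction maps. Hence
Kiehl's Theorems A and B \cite{Kie} apply to these spaces.

Biesbrouck \cite{Bie} studies Stein spaces through their algebras of
functions. Wu \cite{Wu} develops polynomial convexity and proves a
non-archimedean version of Rossi's local maximum principle. We are concerned
with the structure of the spectrum of $\OO(X)$ when $X$ is not known to be
Stein. It is essential here that $X$ has no boundary. Liu \cite{Liu} found
compact analytic domains whose algebra of functions is not affinoid.

\subsection{Taylor series and the Berkovich topology}

The complex theory rests on the following observation. A character of $\OO(X)$
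which is bounded on a given compact set can be moved, by Taylor expansion,
through a polydisc of fixed radius. This produces a chart of the spectrum.

Over $K$, the same argument gives a polydisc only after a field extension, and
its image in the Berkovich space may be a single point. For example, the Gauss
point is fixed by all translations of norm at most $1$. So Taylor expansion
does not show that a character above such a point has any neighbours. Nor does
it prevent infinitely many sheets, lying over different residue classes, from
accumulating at this character. Most of the paper deals with these two
problems.

\subsection{Outline of the paper}

In Section \ref{sec: thick}, we study polynomials at \emph{thick points},
which are the points fixed by small translations. In Section
\ref{sec: relations}, we show that the functions on a Riemann domain have
bounded rank over the polynomials of degree $D$, up to an error which is
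exponentially small in $D$. This is a counting argument in the tradition of
Siegel and Bishop \cite{Bis}.

The two results are combined in Section \ref{sec: semicontinuity}. The size of
a function on a fibre of the spectrum is measured by minors of the approximate
relations. These minors are polynomials, and so information passes from one
fibre to the nearby ones. The idea that rapid rational approximation controls
analytic continuation goes back to Gonchar \cite{Gon}. We construct charts of
the spectrum in Section \ref{sec: local} and glue them in Section
\ref{sec: envelopes}. We now state the results.

\subsection{Limits of polynomials at thick points}

For $0<\eps\le r<1$, let $\TT_\eps$ be the set of points of the closed
polydisc of radius $r$ in $\A^n$ which are fixed by a generic translation of
size $\eps$, see \S\ref{subsec: thick}.

\begin{theointro}
Let $P_D\in K[z_1,\dots,z_n]$ have degree at most $D$ and Gauss norm $1$. Then
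the pointwise limit of $\frac1D\log|P_D|$ along any non-principal ultrafilter
is continuous on $\TT_\eps$.
\end{theointro}

A more general statement is given in Theorem \ref{thm: continuity}. We
approximate the limit uniformly by piecewise affine functions in the
valuations of finitely many polynomials. This is a variant of Demailly's
approximation \cite{Dem}. Non-archimedean versions of that method were
obtained with multiplier ideals in \cite{BFJ}, with test ideals in
\cite{GJKM}, and on the disc in \cite{Ste}.

\subsection{Envelopes of holomorphy}

A \emph{Riemann domain} over an analytic space $Y$ is an \'etale morphism
$X\to Y$ with $X$ separated and $\sigma$-compact. Our main result is the
following.

\begin{theointro}
Let $Y$ be a smooth Stein space of pure dimension over $K$, and let $X$ be a
Riemann domain over $Y$. Then there are a Riemann domain $\widetilde X$ over
$Y$ and a $Y$-morphism $\iota\colon X\to\widetilde X$ with the following
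properties:
\begin{enumerate}
\item The space $\widetilde X$ is Stein.
\item The map $\iota^*\colon\OO(\widetilde X)\to\OO(X)$ is an isomorphism of
Fr\'echet algebras.
\item Every morphism from $X$ to a Stein space factors uniquely through
$\iota$.
\end{enumerate}
\end{theointro}

We prove this in Theorem \ref{thm: envelope}. In particular, $\OO(X)$ is
always the algebra of a smooth Stein space.

\subsection{Domains of holomorphy}

An open subset $U$ of $Y$ is a \emph{domain of holomorphy} if its functions
cannot all be continued along a connected Riemann domain which leaves $U$, see
Definition \ref{def: domain of holomorphy}.

\begin{theointro}
A $\sigma$-compact open subset of a smooth Stein space of pure dimension is a
domain of holomorphy if and only if it is Stein.
\end{theointro}

This is Theorem \ref{thm: Cartan-Thullen}. We also show in Corollary
\ref{cor: convex} that a holomorphically convex Riemann domain over $Y$ is
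Stein. We make no claim about ramified domains or singular $Y$.

\subsection{Notation and conventions}\label{subsec: notation}

We write $K^\circ$ for the valuation ring of $K$, and we fix $\varpi\in K$
with $0<|\varpi|<1$. Analytic spaces and \'etale morphisms are meant in the
sense of Berkovich \cite{Ber90,Ber93}, so \'etale morphisms have no boundary.
The \'etale germs over a point $y$ correspond to the finite separable
extensions of $\HH(y)$ \cite[Theorem 3.4.1]{Ber93}. In particular, an \'etale
morphism is a local isomorphism at a point with trivial residue extension.

A \emph{test field} $L$ is a complete and algebraically closed valued
extension of $K$. A \emph{geometric point} is a point with values in a test
field. The analytic affine space $\A^n$ has coordinates $z=(z_1,\dots,z_n)$.
We write $|v|$ for the maximum norm of a vector, $\|P\|$ for the Gauss norm of
a polynomial and $\partial_\alpha$ for the Hasse derivatives. For compact
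sets, $W\Subset W'$ means that $W$ lies in the interior of $W'$.

The spectrum of a Banach algebra $B$ is denoted by $\MM(B)$. By Shilov's
theorem \cite[Theorem 7.4.1]{Ber90}, each of its open and closed subsets is
cut out by an idempotent. If $S$ is Stein, then every continuous homomorphism
$\OO(S)\to\OO(X)$ comes from a unique morphism $X\to S$. This follows at once
from an affinoid exhaustion of $S$.

\section{Polynomials at thick points}\label{sec: thick}

In this section, we prove the continuity theorem. We fix real numbers
$0<\eps\le r<1$ with $\eps\in|K^\times|$.

\subsection{Thick points}\label{subsec: thick}

For $x\in\A^n$, we define $x_\eps\in\A^n$ by
\[
|P(x_\eps)|=\max_\alpha|\partial_\alpha P(x)|\,\eps^{|\alpha|}
\qquad(P\in K[z]).
\]
Let $a\in L^n$ lie above $x$. A vector $v$ over a larger test field is called
\emph{generic of size $\eps$} if it lies above the Gauss point of the polydisc
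of radius $\eps$ over $L$. In this case, $a+v$ lies above $x_\eps$. The map
$x\mapsto x_\eps$ is continuous and idempotent, and $x_\eps\to x$ for
$\eps\to0$. We consider the compact set
\[
\TT_\eps=\{x\in\A^n\mid x=x_\eps,\ |z(x)|\le r\}.
\]
For $x$ in the closed unit polydisc, we have
$\max_\alpha|\partial_\alpha P(x)|=\|P\|$, and hence
\begin{equation}\label{eq: Bernstein}
\eps^{\deg P}\|P\|\le|P(x_\eps)|\le\|P\|.
\end{equation}

\subsection{Approximate roots}

The point of the next result is that its constant is independent of $P$ and
$N$. In positive characteristic, we use the Frobenius roots known from the
theory of test ideals \cite{BMS}.

\begin{prop}\label{prop: roots}
Assume that $K$ is algebraically closed. There is a constant $C\ge1$,
depending only on $K$, $n$ and $\eps$, with the following property. For every
non-zero $P\in K^\circ[z]$ and every integer $N\ge1$, there is a set
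$\mathcal Q\subset K^\circ\langle z\rangle$ such that
\[
C^{-1}|P(x)|^{1/N}\le\sup_{Q\in\mathcal Q}|Q(x)|\le C\,|P(x)|^{1/N}
\qquad(x\in\TT_\eps).
\]
\end{prop}

\begin{proof}
The set $\mathcal Q$ will be finite or a null sequence, so all three terms
will be continuous. As the $K$-points are dense in the unit polydisc, it is
enough to consider $x=a_\eps$ with $a\in(K^\circ)^n$. We write
$|P|_a=|P(a_\eps)|$. If the residue characteristic is $p>0$, then
\eqref{eq: Bernstein} allows us to choose a power $q$ of $p$ so large that
$k=\lceil q/N\rceil$ satisfies
\[
\eps^n|P|_a^{1/N}\le|P|_a^{k/q}\le|P|_a^{1/N}\qquad\text{for all }a.
\]

\emph{Case 1: $K$ has characteristic $p$.} We write
\[
P^k=\sum_\alpha z^\alpha Q_\alpha^q=\sum_\beta(z-a)^\beta(Q'_\beta)^q,
\]
where $\alpha,\beta\in\{0,\dots,q-1\}^n$ and
$Q_\alpha,Q'_\beta\in K^\circ[z]$. The first expansion gives
$|P|_a^{k/q}\le\max|Q_\alpha|_a$. The terms of the second one involve disjoint
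sets of monomials in $z-a$, so $\eps^{|\beta|}|Q'_\beta|_a^q\le|P|_a^k$. Each
$Q_\alpha^q$ is a $K^\circ$-linear combination of the $(Q'_\beta)^q$. Hence
$|Q_\alpha|_a\le\eps^{-n}|P|_a^{k/q}$, and $\mathcal Q=\{Q_\alpha\}$ works with
$C=\eps^{-n}$.

\emph{Case 2: the residue characteristic is $0$.} In Case 1, the $Q_\alpha$
have degree at most $d=\deg P$. We may replace them by $M=\binom{n+d}n$
generators of the $K^\circ$-module which they span. Fix $n$, $d$ and $N$. Then
Case 1 proves the following sentence in the language of valued fields: for
every element of absolute value $\eps\in(0,1)$ and every integral $P\ne0$ of
degree $\le d$, there are integral $Q_1,\dots,Q_M$ of degree $\le d$ such that
\[
\eps^{nN}|P|_a\le\max_j|Q_j|_a^N\le\eps^{-nN}|P|_a
\qquad\text{for all integral }a.
\]
It holds in a field of each positive characteristic, hence in an ultraproduct
of residue characteristic $0$. By Robinson's theorem \cite{Rob}, all
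non-trivially valued algebraically closed fields of residue characteristic $0$
satisfy the same sentences. So it holds in $K$.

\emph{Case 3: $K$ has mixed characteristic $(0,p)$.} We use the perfectoid
algebra $S=K\langle z^{1/p^\infty}\rangle$. Choose $\eta>0$ smaller than
$\eps^{\deg P}\|P\|$. By Scholze's approximation lemma
\cite[Corollary 6.7(i)]{Sch}, there is $g$ in the tilt of $S$ such that
$\max(|g^\sharp|,\eta)=\max(|P|,\eta)$ on $\MM(S)$. Then
$h=(g^{k/q})^\sharp$ has norm at most $1$. We expand
\[
h=\sum_\alpha z^\alpha Q_\alpha,\qquad\alpha\in(\Z[1/p]\cap[0,1))^n,
\]
where the $Q_\alpha\in K^\circ\langle z\rangle$ tend to $0$. Evaluation at a
point above $a_\eps$ gives $|P|_a^{k/q}\le\max|Q_\alpha|_a$.

For the other inequality, let $\ell_\alpha\colon S\to K$ send
$\sum z^\beta F_\beta$ to $F_\alpha(1,\dots,1)$. It has norm at most $1$ and
kills the ideal generated by the $z_i-1$. Let $e\in K$ with $|e|=\eps$.
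Putting $T_i=0$, we extend $\ell_\alpha$ to the rational localization
\[
S'=S\langle T_1,\dots,T_n\rangle/\overline{(eT_i-z_i+1)_i},
\]
where it is bounded by the quotient norm. The algebra $S'$ is perfectoid
\cite[Theorem 6.3]{Sch} and hence uniform. So its quotient norm is at most
$C_0$ times its spectral norm for some $C_0\ge1$.

Suppose that $|a_i|\ge\eps$ for all $i$. We choose compatible roots of the
$a_i$ and apply $\ell_\alpha$ to $h(a_1z_1,\dots,a_nz_n)$. This gives
\[
\eps^n|Q_\alpha(a)|\le|a^\alpha Q_\alpha(a)|
\le C_0\sup_{|z-a|\le\eps}|h|\le C_0|P|_a^{k/q}.
\]
On any polydisc of radius $\eps$, the maximum of $|Q_\alpha|$ is attained at a
$K$-point whose coordinates have absolute value at least $\eps$. Thus
$|Q_\alpha|_a\le C_0\eps^{-n}|P|_a^{k/q}$ for all $a$, and we take
$C=C_0\eps^{-n}$.
\end{proof}

\subsection{The continuity theorem}

Let $\omega$ be an ultrafilter on a set $I$, and let $(D_i)_{i\in I}$ be
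positive integers with $\lim_\omega D_i=\infty$. A family of subsets
$\mathcal P_i\subset K[z]$ is called \emph{moderate} if there is $c>0$ such
that all $P\in\mathcal P_i$ have degree at most $cD_i$ and
\[
e^{-cD_i}\le\sup_{P\in\mathcal P_i}\|P\|\le e^{cD_i}.
\]

\begin{thm}\label{thm: continuity}
For a moderate family, the function
\[
\varphi(x)=\lim_\omega\frac1{D_i}\log\sup_{P\in\mathcal P_i}|P(x)|
\]
is finite and continuous on $\TT_\eps$.
\end{thm}

\begin{proof}
Base change induces a continuous surjection between the compact sets
$\TT_\eps$, so we may assume that $K$ is algebraically closed. After scaling,
we have $\mathcal P_i\subset K^\circ[z]$. By \eqref{eq: Bernstein}, the
functions under the limit are uniformly bounded on $\TT_\eps$.

Fix an integer $t\ge1$. We apply Proposition \ref{prop: roots} with
$N=\lceil D_i/t\rceil$ to all non-zero $P\in\mathcal P_i$, and we let
$\mathcal Q_i$ be the union of the resulting sets. Then
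\[
\psi(x)=\lim_\omega\s up_{Q\in\mathcal Q_i}|Q(x)|
\quad\text{satisfies}\quad|\log\psi-t\varphi|\le\log C.
\]
These suprema are bounded below on $\TT_\eps$ by a positive number which does
not depend on $i$. Truncating an element of $K^\circ\langle z\rangle$ in
degree $d$ changes it on $\TT_\eps$ by at most $r^{d+1}$. So we may assume
that all $\mathcal Q_i$ lie in the space $E$ of polynomials of degree at most
$d$, where $d$ depends on $t$ but not on $i$.

On the dual space $E^*$, consider the seminorm
$\nu(\ell)=\lim_\omega\sup_{Q\in\mathcal Q_i}|\ell(Q)|$. We choose a basis
$(\ell_j)$ with $\nu(\sum c_j\ell_j)\ge\frac12\max|c_j|\nu(\ell_j)$, and we
denote the dual basis of $E$ by $(F_j)$. We claim that
\begin{equation}\label{eq: finite max}
\psi(x)\le\max_j\nu(\ell_j)|F_j(x)|\le4\psi(x).
\end{equation}
The first inequality follows from $Q=\sum\ell_j(Q)F_j$. For the second one, we
may assume $F_j(x)\ne0$. On the finite dimensional image of $E$ in $\HH(x)$,
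there is a $K$-linear form $\lambda$ with $\lambda(F_j(x))=1$ and of norm at
most $2/|F_j(x)|$. The form $\ell(Q)=\lambda(Q(x))$ has coefficient $1$ at
$\ell_j$. Hence $\frac12\nu(\ell_j)\le\nu(\ell)\le2\psi(x)/|F_j(x)|$, which
proves the claim.

By \eqref{eq: finite max}, the function $\varphi$ differs from a continuous
function by at most $t^{-1}\log(4C)$. Since $t$ is arbitrary, $\varphi$ is
continuous.
\end{proof}

\section{Approximate linear relations}\label{sec: relations}

The following notation is used from here until \S\ref{subsec: affine case}.
Let $\pi\colon X\to\A^n$ be a Riemann domain and let $R=\OO(X)$. This is a
Fr\'echet algebra over $K[z]$. Its topology is given by the supremum seminorms
$\|\ \|_W$ for the compact subsets $W$ of $X$. We write $B_W$ for the
separated completion of $R$ for $\|\ \|_W$, and we put $Z_W=\MM(B_W)$. The
\emph{spectrum} $Z=\bigcup_WZ_W$ is the set of continuous multiplicative
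seminorms on $R$. Restriction to $K[z]$ gives a map $\pi\colon Z\to\A^n$.

For a test field $L$ and $a\in L^n$, let $Z_W(a)$ be the set of $K$-algebra
homomorphisms $\xi\colon R\to L$ with $\xi(z)=a$ and $|\xi(f)|\le\|f\|_W$ for
all $f$. We call them \emph{characters}. When finitely many compact sets are
given, we rescale the coordinates so that $|z|\le r<1$ on all of them.

\subsection{Translation of characters}

Since $\pi$ is \'etale, the operators $\partial_\alpha$ act on $R$.

\begin{lem}\label{lem: Taylor}
For $W\Subset W'$, there is $\eps_0>0$ such that
$\|\partial_\alpha f\|_W\le\eps_0^{-|\alpha|}\|f\|_{W'}$ for all $f\in R$ and
all $\alpha$. If $\xi\in Z_W(a)$ and $v\in L^n$ with $|v|<\eps_0$, then
\[
(\xi+v)(f)=\sum_\alpha\xi(\partial_\alpha f)v^\alpha
\]
defines a character $\xi+v\in Z_{W'}(a+v)$. We have $(\xi+v)+(-v)=\xi$ and
\[
|(\xi+v)(f)-\xi(f)|\le|v|\,\eps_0^{-1}\|f\|_{W'}.
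\]
\end{lem}

\begin{proof}
The \'etale morphism $(x,x')\mapsto(x,\pi(x')-\pi(x))$ from $X\times X$ to
$X\times\A^n$ is a local isomorphism along the diagonal. So every point of $W$
has an affinoid neighbourhood $V$ with a morphism from the product of $V$ and
a small polydisc to $W'$ which lifts $(x,v)\mapsto\pi(x)+v$. The pull-back of
$f$ is $\sum\partial_\alpha f\cdot v^\alpha$. This gives the first inequality
by compactness of $W$. The remaining claims follow from it and from the formal
identities for Hasse derivatives.
\end{proof}

\subsection{A counting argument}

We fix $W\Subset W'$ and put $R^\circ=\{f\in R\mid\|f\|_{W'}\le1\}$.

\begin{lem}\label{lem: entropy}
There is $c>0$ with the following property. For every $t\ge1$, there are an
integer $N\le ct^n$ and a linear map $\Theta\colon R\to K^N$ such that
\[
|\Theta f|\le c,\qquad\|f\|_W\le\max(|\Theta f|,ce^{-t})
\qquad(f\in R^\circ).
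\]
\end{lem}

\begin{proof}
By Krasner's lemma and \S\ref{subsec: notation}, the germ of $X$ at a point
$x\in W$ is a germ of the analytification of a smooth affine scheme of
dimension $n$. After localizing this scheme, we may choose generators
$t_1,\dots,t_s$ of its coordinate ring such that $|t_i(x)|<1$ and such that
$V=\{|t|\le1\}$ is identified with an affinoid neighbourhood of $x$ in $W'$.
For $\rho<1$ close to $1$, the set $V_\rho=\{|t|\le\rho\}$ is still a
neighbourhood of $x$. By compactness, it is enough to prove the claim with
$V_\rho$ in place of $W$.

The norm of the reduced affinoid algebra $\OO(V)$ is equivalent to the
supremum norm, and the surjection $K\langle t\rangle\to\OO(V)$ has a bounded
linear section \cite[\S2.7.1, \S6.2.4]{BGR}. We lift $f$ by this section and
truncate in degree $d=\lceil t/|\log\rho|\rceil$. The resulting function
$f_d$ on $V$ depends linearly on $f$. For $f\in R^\circ$, we have
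$\|f_d\|_V=O(1)$ and $\|f-f_d\|_{V_\rho}=O(e^{-t})$. As the scheme has
dimension $n$, the monomials of degree at most $d$ span a subspace of $\OO(V)$
of dimension $O(d^n)$. We let $\Theta f$ be the coordinate vector of $f_d$ in
a $\frac12$-orthogonal basis of this subspace whose elements have norms in
$(|\varpi|,1]$.
\end{proof}

Let $A,D\ge1$ be integers, and let $K^\circ[z]_D$ be the module of integral
polynomials of degree at most $D$. We say that $f\in R^\circ$ \emph{depends
on} $e_1,\dots,e_k\in R^\circ$ if there are
$s,b_1,\dots,b_k\in K^\circ[z]_D$ with
\begin{equation}\label{eq: dependence}
\|s\|>|\varpi|^D,\qquad\Bigl\|sf-\sum_lb_le_l\Bigr\|_W\le|\varpi|^{AD}.
\end{equation}

\begin{prop}\label{prop: relations}
For every $A$, there is an integer $m\ge1$ such that the following holds for
all $D$:
\begin{enumerate}
\item There are $e_1,\dots,e_m\in R^\circ$ on which every $f\in R^\circ$
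depends.
\item For every $h\in R^\circ$, there is
$F=\sum_{i=0}^mq_iT^i$ with $q_i\in K^\circ[z]_D$ such that
$\max\|q_i\|>|\varpi|^D$ and $\|F(z,h)\|_W\le|\varpi|^{AD}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a sequence $e_1,\dots,e_k$ in $R^\circ$ in which no term depends on
its predecessors. It is enough to bound $k$ independently of $D$. Indeed, (i)
then follows by taking a maximal such sequence and (ii) by looking at
$1,h,h^2,\dots$.

We use Lemma \ref{lem: entropy} with $t=O(D)$ such that
$ce^{-t}\le|\varpi|^{AD}$. Then $N=O(D^n)$. Consider the finitely generated
lattices
\[
M_j=\varpi^{AD}(K^\circ)^N+\sum_{l\le j}\Theta\bigl(K^\circ[z]_D\,e_l\bigr)
\subset K^N.
\]
A finitely presented torsion module $\bigoplus K^\circ/a_iK^\circ$ has the
length $-\sum\log|a_i|$, which is additive in exact sequences. Since $M_k$
lies in the ball of radius $\max(c,1)$, the length of $M_k/M_0$ is
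$O(D^{n+1})$.

If $s\in K^\circ[z]_D$ and $\Theta(se_j)\in M_{j-1}$, then Lemma
\ref{lem: entropy} gives the second inequality in \eqref{eq: dependence} for
$f=e_j$ and suitable $b_1,\dots,b_{j-1}$. So $s$ is divisible by $\varpi^D$.
It follows that $M_j/M_{j-1}$ surjects onto
$K^\circ[z]_D/\varpi^DK^\circ[z]_D$, and hence has length at least
$|\log|\varpi||\,D^{n+1}/n!$. This bounds $k$.
\end{proof}

\subsection{The fibres of the spectrum}

\begin{prop}\label{prop: finite}
For every compact $W$, the cardinality of $Z_W(a)$ is bounded independently of
$L$ and of $a\in L^n$. The set $Z_W(a)$ does not change if $L$ is enlarged.
\end{prop}

\begin{proof}
Let $W\Subset W'\Subset W''$, and let $v$ be generic of a sufficiently small
size $\eps$. By Lemma \ref{lem: Taylor}, the set $Z_W(a)$ injects into
$Z_{W'}(a+v)$. We choose $A$ with $|\varpi|^A<\eps|\varpi|$ and take $m$ from
Proposition \ref{prop: relations} for $W'\Subset W''$.

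Suppose that $Z_{W'}(a+v)$ contains $m+1$ characters. Since $K$ is infinite,
they take distinct values on some $h$ with $\|h\|_{W''}\le1$. For every $D$,
the polynomial $F(a+v,T)$ from Proposition \ref{prop: relations}(ii) has
absolute value at most $|\varpi|^{AD}$ at these $m+1$ fixed values. By
\eqref{eq: Bernstein}, one of its coefficients has absolute value at least
$(\eps|\varpi|)^D$. For large $D$, this contradicts Lagrange interpolation.

Suppose that a character above $a$ with values in a larger field takes a value
$c\notin L$. For all sufficiently small $b\in L$, there is an isometric
$L$-embedding of $L(c)$ which sends $c$ to $c+b$. By amalgamation of valued
fields, we obtain arbitrarily many characters above $a$. This contradicts the
first claim.
\end{proof}

\begin{cor}\label{cor: peak}
Let $P\in K[z][T]$ be monic, let $y\in\A^n$, and let $\Sigma$ be a subset of
the fibre of $\MM(B_W[T]/(P))$ over $y$. Then there is $g\in R[T]$ with
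$|g|>1$ on $\Sigma$ and $|g|<1$ on the rest of this fibre. The same holds for
the fibre of $Z_W$, with $g\in R$.
\end{cor}

\begin{proof}
The fibre is finite. It is the spectrum of the quotient of
$(B_W[T]/(P))\widehat\otimes_K\HH(y)$ by the closure of the ideal $(z-z(y))$.
The fractions $g/s$ with $g\in R[T]$, $s\in K[z]$ and $s(y)\ne0$ are dense in
this algebra. We approximate the idempotent of $\Sigma$ by such a fraction.
Then a constant multiple of a high power of $g$ has the required property. For
the last claim, take $P=T$.
\end{proof}

\section{Semicontinuity along the fibres}\label{sec: semicontinuity}

We now compare the fibres of the spectrum over neighbouring thick points. We
fix compact sets $W\Subset W'$ in $X$, a size $\eps$ as in Section
\ref{sec: thick}, and a non-principal ultrafilter $\omega$ on the positive
integers.

\subsection{Growth rates}

\begin{definition}\label{def: rate}
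Let $k\ge1$. For every integer $E\ge1$, suppose that we are given
\begin{enumerate}
\item a monic polynomial $Q_E\in K[z][T]$ of fixed positive degree in $T$,
whose coefficients have degree $O(E)$ and Gauss norm at most $e^{O(E)}$;
\item a polynomial $g_E\in R[T_1,\dots,T_k]$ of bounded degree, whose
coefficients have norm at most $e^{O(E)}$ on $W'$.
\end{enumerate}
For $x\in\TT_\eps$ and $a\in L^n$ above $x$, we define the \emph{growth rate}
\[
\lambda_W(x)=\lim_{E\to\omega}\ \frac1E\,\min_\tau\ \max_{\xi\in Z_W(a)}
\log|g_E(\xi,\tau)|\ \in\R\cup\{-\infty\}.
\]
Here $\tau$ runs through the $k$-tuples of roots of $Q_E(a,T)$, and the
maximum of the empty set is $-\infty$. By Proposition \ref{prop: finite}, this
does not depend on $L$ or $a$. We define $\lambda_{W'}$ in the same way.
\end{definition}

\begin{thm}\label{thm: semicontinuity}
Let $y\in\TT_\eps$ and $t\in\R$.
\begin{enumerate}
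\item If $\lambda_W(y)>t$, then $\lambda_{W'}>t$ on a neighbourhood of $y$ in
$\TT_\eps$.
\item If $\lambda_{W'}(y)<t$, then $\lambda_W<t$ on a neighbourhood of $y$ in
$\TT_\eps$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section. We first rescale the variables
$T_i$ and the polynomials $g_E$ by suitable powers of $\varpi^E$. This shifts
both growth rates by the same constant. So we may assume that
$Q_E\in K^\circ[z][T]$ and $g_E\in R^\circ[T_1,\dots,T_k]$, where $R^\circ$ is
the unit ball of $\|\ \|_{W'}$. Then all the roots $\tau_i$ lie in $L^\circ$.

\subsection{The lattice of relations}

We fix $\gamma\in K$ with $0<|\gamma|\le(\eps|\varpi|)^3$. It will be
important that $\gamma$ does not depend on the parameter $A$ below.

\begin{cons}\label{cons: lattice}
Let $A,D\ge1$, and choose $e_1,\dots,e_m$ as in Proposition
\ref{prop: relations}(i). For every $f\in R^\circ$, we choose
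$s_f\in K^\circ[z]_D$ and $b_f\in K^\circ[z]_D^m$ satisfying
\eqref{eq: dependence}. We put
\[
\Lambda=\Bigl\{\rho\in K^\circ[z]_{3D}^m\ \Big|\
\bigl\|\textstyle\sum_l\rho_le_l\bigr\|_W\le|\varpi|^{AD}\Bigr\}.
\]
Let $a\in L^n$ lie above a point of $\TT_\eps$, and let $\Lambda(a)$ be the
$L^\circ$-module generated by the vectors $\rho(a)$. It lies between
$\varpi^{AD}(L^\circ)^m$ and $(L^\circ)^m$. By Cramer's rule, the associated
norm on $L^m$ is given by
\begin{equation}\label{eq: Cramer}
\nu_a(w)\coloneqq\inf\{|c|\mid w\in c\Lambda(a)\}
=\frac{\sup|\det(w,\rho_2(a),\dots,\rho_m(a))|}
{\sup|\det(\rho_1(a),\dots,\rho_m(a))|},
\end{equation}
where the $\rho_i$ run through $\Lambda$. By \eqref{eq: Bernstein}, we have
$|s_f(a)|\ge(\eps|\varpi|)^D$. Hence
\[
\alpha(f)\coloneqq\gamma^D\,b_f(a)/s_f(a)\in(L^\circ)^m.
\]
\end{cons}

\begin{lem}\label{lem: linear}
The map $\alpha$ induces an $L^\circ$-linear map from
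$\mathcal R\coloneqq R^\circ\otimes_{K^\circ}L^\circ$ to
$(L^\circ)^m/\Lambda(a)$, which vanishes on the ideal $(z-a)\mathcal R$.
\end{lem}

\begin{proof}
Let $f=cf'+f''$ with $c\in K^\circ$ and $f',f''\in R^\circ$. With the obvious
abbreviations, \eqref{eq: dependence} shows that
$\rho=s's''b-css''b'-ss'b''$ belongs to $\Lambda$. By the choice of $\gamma$,
we get
\[
\alpha(f)-c\alpha(f')-\alpha(f'')
=\frac{\gamma^D}{(ss's'')(a)}\,\rho(a)\in\Lambda(a).
\]
For $f'=z_if$, the vector $sb'-z_is'b$ belongs to $\Lambda$. It follows in the
same way that $\alpha(z_if)-a_i\alpha(f)\in\Lambda(a)$.
\end{proof}

We fix positive integers $A$ and $N$. For a pair $(E,j)$ of positive integers,
we use Construction \ref{cons: lattice} with $D=jE$. Reduction modulo
$Q_E(T_1),\dots,Q_E(T_k)$ gives
\[
g_E^{Nj}\equiv\sum_If_IT^I\qquad\text{with }f_I\in R^\circ.
\]
The multi-index $I$ runs through a finite set which does not depend on
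$(E,j)$. For a tuple $\tau$ of roots of $Q_E(a,T)$, we put
\begin{gather*}
w(a,\tau)=\sum_I\tau^I\alpha(f_I),\qquad
\ell_{E,j}(a,\tau)=\frac1D\log\max\bigl(1,\nu_a(w(a,\tau))\bigr),\\
\mu_{W,E}(a,\tau)=\frac1E\max_{\xi\in Z_W(a)}\log|g_E(\xi,\tau)|.
\end{gather*}
We also write $A'=-A\log|\varpi|$ and $\kappa=-\log|\gamma|$. Note that
$0\le\ell_{E,j}\le A'$.

\begin{lem}\label{lem: estimates}
For fixed $E$, $a$ and $\tau$, we have
\[
N\mu_{W,E}(a,\tau)+A'-\kappa\ \le\ \lim_{j\to\omega}\ell_{E,j}(a,\tau)\ \le\
\max\bigl(0,\,N\mu_{W',E}(a,\tau)+A'\bigr).
\]
\end{lem}

\begin{proof}
We write $w=w(a,\tau)$. For $\xi\in Z_W(a)$, consider the linear form
$\langle u\rangle=\sum u_l\xi(e_l)$ on $L^m$. It is bounded by $|\varpi|^{AD}$
on $\Lambda(a)$, and \eqref{eq: dependence} gives
\[
\bigl|\langle w\rangle-\gamma^Dg_E(\xi,\tau)^{Nj}\bigr|\le|\varpi|^{AD}.
\]
Hence $|\gamma|^D|g_E(\xi,\tau)|^{Nj}\le|\varpi|^{AD}\max(1,\nu_a(w))$, which
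proves the first inequality.

The second inequality is trivial if $\mu_{W',E}(a,\tau)=0$. Otherwise, let
$c\in L$ with $E\mu_{W',E}(a,\tau)<\log|c|<0$, and put
$h=g_E(\,\cdot\,,\tau)\in\mathcal R$. By Proposition \ref{prop: finite}, the
spectrum of the Banach algebra
$(B_{W'}\widehat\otimes_KL)/\overline{(z-a)}$ is $Z_{W'}(a)$. So the spectral
radius of $h$ in this algebra is less than $|c|$. The elements of
$R\otimes_KL$ of tensor seminorm less than $|\varpi|$ belong to $\mathcal R$.
For some $i_0\ge1$, we therefore have
\[
h^{i_0}-c^{i_0}h'\in(z-a)(R\otimes_KL)\qquad\text{with }h'\in\mathcal R.
\]
Choose a non-zero $b_0\in L^\circ$ with
$b_0(h^{i_0}-c^{i_0}h')\in(z-a)\mathcal R$. For every $l\ge0$, the element
$h^{i_0}-c^{i_0}h'$ divides $h^{li_0}-(c^{i_0}h')^l$ in the ring
$\mathcal R$. With $b=b_0c^{i_0}$, we obtain
\[
bh^i\in c^i\mathcal R+(z-a)\mathcal R\qquad\text{for all }i\ge0.
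\]
Since $h^{Nj}\equiv\sum f_I\otimes\tau^I$ modulo $(z-a)\mathcal R$, Lemma
\ref{lem: linear} shows that $bw\in c^{Nj}(L^\circ)^m+\Lambda(a)$. Thus
\[
\nu_a(w)\le|b|^{-1}\max\bigl(1,|c|^{Nj}|\varpi|^{-AD}\bigr).
\]
The constant $b$ does not depend on $j$. We take the limit in $j$ and then let
$|c|$ decrease to its infimum.
\end{proof}

\begin{lem}\label{lem: min continuous}
The following function is continuous on $\TT_\eps$, where $a$ is any geometric
point above $x$:
\[
\varphi(x)=\lim_{E\to\omega}\lim_{j\to\omega}\min_\tau\ell_{E,j}(a,\tau).
\]
\end{lem}

\begin{proof}
The iterated limit is the limit along an ultrafilter on the set of pairs
$(E,j)$, and $D=jE$ tends to infinity along it. The algebra
\[
S_E=K[z][T_1,\dots,T_k]/(Q_E(T_1),\dots,Q_E(T_k))
\]
is free over $K[z]$ of a fixed rank $M$. We count the $M$ tuples $\tau$ with
multiplicities. Let $s=\prod_Is_{f_I}$. Then $s(a)w(a,\tau)$ is the value at
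$(a,\tau)$ of a vector $\widetilde w\in S_E^m$. This vector does not depend on
$a$, and its coefficients lie in $K^\circ[z]$ and have degree $O(D)$.

For a real number $t\ge0$, put $i=\lfloor tD/|\log|\varpi||\rfloor$. Let
$\mathcal L\subset S_E$ be the set of all elements
\[
\det(\widetilde w,\rho_2,\dots,\rho_m)\quad\text{and}\quad
\varpi^{-i}s\det(\rho_1,\dots,\rho_m)\qquad(\rho_1,\dots,\rho_m\in\Lambda).
\]
For finitely many $u_l\in\mathcal L$ and indeterminates $X_l$, take the norm
of $\sum X_lu_l$ from $S_E[X]$ to $K[z][X]$. Let $\mathcal P\subset K[z]$ be
the set of all coefficients of all these norms. The Gauss norm is
multiplicative, so
\[
\sup_{P\in\mathcal P}|P(x)|=\prod_\tau\ \sup_{u\in\mathcal L}|u(a,\tau)|.
\]
The sets $\mathcal P$ form a moderate family, and so do the sets
$\{s\det(\rho_1,\dots,\rho_m)\}$. For the lower bound, we use that
$s\varpi^{mAD}$ belongs to the latter set. By \eqref{eq: Cramer} and Theorem
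\ref{thm: continuity}, the limit of $\sum_\tau\max(\ell_{E,j}(a,\tau),t)$ is a
continuous function of $x$.

We arrange the $M$ numbers $\ell_{E,j}(a,\tau)$ in increasing order and denote
their limits by $\varphi_1(x)\le\dots\le\varphi_M(x)$. We have shown that
$\sum_l\max(\varphi_l,t)$ is continuous for every $t\ge0$. On the compact set
of increasing tuples in $[0,A']^M$, these sums are continuous and separate
points, so they define the topology. Hence $\varphi=\varphi_1$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: semicontinuity}]
For every choice of $A$ and $N$, Lemmas \ref{lem: estimates} and
\ref{lem: min continuous} give a continuous function $\varphi$ with
\[
N\lambda_W+A'-\kappa\le\varphi\le\max(0,N\lambda_{W'}+A').
\]
The constant $\kappa$ is independent of $A$ and $N$.

For (i), we choose $N$ with $\lambda_W(y)-\kappa/N>t$ and then $A$ with
$Nt+A'>0$. The inequality $\varphi>Nt+A'$ holds at $y$ and hence near $y$, and
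it implies $\lambda_{W'}>t$.

For (ii), we choose $t'\in\R$ with $\lambda_{W'}(y)<t'<t$, then $N$ with
$t'+\kappa/N<t$, and then $A$ with $Nt'+A'>0$. The inequality $\varphi<Nt'+A'$
holds at $y$ and hence near $y$, and it implies $\lambda_W<t$.
\end{proof}

\section{The local structure of the spectrum}\label{sec: local}

In this section, we construct charts of $Z$. We first identify their
geometric points. Then we show that the elements of $R$ are analytic on them.

\subsection{Branches}

\begin{definition}\label{def: branch}
Let $\chi\in Z_W$ and $y=\pi(\chi)$. A \emph{branch of $Z_W$ at $\chi$}
consists of an open neighbourhood $V$ of $y$, an open and closed subset $\NN$
of $Z_W\cap\pi^{-1}(V)$, a monic $P\in K[z][T]$, a function $f\in R$ and a
number $\delta>0$, subject to the following conditions:
\begin{enumerate}
\item The only point of $\NN$ above $y$ is $\chi$.
\item For every geometric point $a$ of $V$, the roots $\beta$ of $P(a,T)$ are
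simple and have mutual distances greater than $\delta$.
\item For every such $a$, the relation $|\xi(f)-\beta|<\delta$ is a bijection
between these roots and the characters $\xi\in Z_W(a)$ which lie above $\NN$.
\end{enumerate}
\end{definition}

\begin{art}\label{art: chart}
The equation $P=0$ defines a finite \'etale cover $U$ of $V$. By (iii), every
geometric point $u$ of $U$ determines a character $\sigma(u)$. Consider the
points of $\MM(B_W[T]/(P))$ which lie above $\NN$ and satisfy
$|f-T|\le\delta$. They form a space which is topologically proper over $V$ and
which maps bijectively to both $U$ and $\NN$. So $\sigma$ induces a
homeomorphism $U\to\NN$. For the same reason, the function
$u\mapsto\sigma(u)(h)$ defines a continuous section $U\to U\times\A^1$ for
every $h\in R$.
\end{art}

\begin{prop}\label{prop: branch}
Let $W_0\Subset W$ and $\chi\in Z_{W_0}$. Then $Z_W$ has a branch at $\chi$.
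\end{prop}

\begin{proof}
We choose compact sets
\[
W_0\Subset W_1\Subset W_2\Subset W_3=W\Subset W_4\Subset W_5\Subset W_6.
\]
Let $L$ be the completed algebraic closure of $\HH(y)$, and let $b\in L^n$ be
the canonical point above $y$. Let $\xi_1,\dots,\xi_d\in Z_{W_0}(b)$ be the
characters which induce $\chi$.

\emph{Step 1: The choice of the data.} We take $f\in R$ with distinct values
$\xi_i(f)$. The coefficients of $\prod(T-\xi_i(f))$ are Galois invariant. By
\cite{Ax}, they lie in the completion of the perfect closure of $\HH(y)$. We
approximate them by values of rational functions of $z$, or by $p$-power roots
of such values in characteristic $p$. We remove these roots by replacing $f$
by a $p$-power of $f$, and we remove the denominators by multiplying $f$ with
a polynomial. This gives a monic $P\in K[z][T]$ of degree $d$ and $\delta>0$
such that the roots $\beta_i$ of $P(b,T)$ satisfy
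\[
|\xi_i(f)-\beta_i|<\delta<|\beta_i-\beta_j|\qquad(i\ne j).
\]

We apply Corollary \ref{cor: peak} twice, for $W_6$. It gives $u\in R$ with
$|u(\chi)|>1$ and $|u|<1$ at the other points of $Z_{W_6}$ above $y$. It also
gives $g\in R[T]$ such that every point of $\MM(B_{W_6}[T]/(P))$ above $y$
satisfies $|u|\ne1$, $|g|\ne1$, $|f-T|\ne\delta$ and
\begin{equation}\label{eq: peak}
|g|>1\quad\Longleftrightarrow\quad|u|>1\ \text{ and }\ |f-T|<\delta.
\end{equation}
By compactness, these conditions and Definition \ref{def: branch}(ii) hold
above an open neighbourhood $V$ of $y$. Then
\[
\NN=\{\chi'\in Z_W\cap\pi^{-1}(V)\mid|u(\chi')|>1\}
\]
is open and closed in $Z_W\cap\pi^{-1}(V)$ and satisfies Definition
\ref{def: branch}(i).

We choose $\eps$ so small that $y_\eps\in V$ and that translations of size
$\eps$ have the following properties. They map $Z_{W_i}$ to $Z_{W_{i+1}}$ for
$i\le5$, they change the value of $u$ by less than $1$, and they change the
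value of $f$ and the roots of $P$ by less than $\delta$. This is possible by
Lemma \ref{lem: Taylor} and by continuity of roots. Let $v$ be generic of size
$\eps$ over $L$.

\emph{Step 2: Every root occurs.} The characters $\xi_i+v$ belong to
$Z_{W_1}(b+v)$. By \eqref{eq: peak}, for every root $\beta$ of $P(b+v,T)$,
there is an index $i$ with $|g(\xi_i+v,\beta)|>1$. In Definition
\ref{def: rate}, we take $k=1$, $Q_E=P$, and for $g_E$ the remainder of $g^E$
modulo $P$. Then $\lambda_{W_1}(y_\eps)>0$. By Theorem
\ref{thm: semicontinuity}(i), we have $\lambda_{W_2}(x_\eps)>0$ and
$x_\eps\in V$ for all $x$ near $y$.

Let $a$ be a geometric point above such an $x$, and let $v'$ be generic of
size $\eps$ over its field. By \eqref{eq: peak}, every root of $P(a+v',T)$ has
distance less than $\delta$ from $\eta(f)$ for some $\eta\in Z_{W_2}(a+v')$
with $|\eta(u)|>1$. Translating by $-v'$, we see that every root of $P(a,T)$
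has distance less than $\delta$ from $\xi(f)$ for some $\xi\in Z_W(a)$ with
$|\xi(u)|>1$.

\emph{Step 3: There are no further sheets.} It remains to show that, for $x$
near $y$ and $a$ above $x$, at most $d$ characters in $Z_W(a)$ satisfy
$|\xi(u)|>1$. Suppose that this is false. Analytic spaces are
Fr\'echet--Urysohn \cite{Poi}, so there is a sequence $x_\nu\to y$ of points
where it fails. By translation, we obtain $d+1$ distinct characters of
$Z_{W_4}$ with $|u|>1$ over a geometric point above each $(x_\nu)_\eps$. Two
distinct characters agree only on a proper closed subspace of the Fr\'echet
space $R$. By Baire's theorem, there is a single $h\in R$ which separates
these $d+1$ characters for every $\nu$. We may assume $\|h\|_{W_6}\le1$.

We choose $A$ with $|\varpi|^A<\eps|\varpi|$ and apply Proposition
\ref{prop: relations}(ii) to $h$, for $W_5\Subset W_6$ and $D=E$. Let $F_E$ be
the resulting polynomial, and put
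\[
Q_E=T^{m+1}+\varpi^{-AE}F_E.
\]
The Gauss norm of $Q_E(b+v,T)$ is at least $(\eps|\varpi|^{1-A})^E$, while its
value at $(\xi_i+v)(h)$ has absolute value at most $1$. For a monic polynomial
$Q$ with roots $\tau$, we have
\[
|Q(c)|=\|Q\|\prod_\tau\frac{|c-\tau|}{\max(1,|\tau|)}.
\]
Hence there is $c_0>0$, independent of $E$, and there are roots
$\tau_1,\dots,\tau_d$ of $Q_E(b+v,T)$ with
\begin{equation}\label{eq: close roots}
|(\xi_i+v)(h)-\tau_i|\le e^{-c_0E}\qquad(i=1,\dots,d).
\end{equation}
We choose $\theta>0$ with $\theta\log|u(\chi)|<c_0$. In Definition
\ref{def: rate}, we now take $k=d$, the above $Q_E$, and
\[
g_E=u^{\lfloor\theta E\rfloor}\prod_{i=1}^d(h-T_i).
\]

We claim that $\lambda_{W_5}(y_\eps)<0$. To see this, we evaluate at the tuple
$(\tau_1,\dots,\tau_d)$, whose entries have absolute value at most $1$. Let
$\eta$ belong to the finite set $Z_{W_5}(b+v)$. Then
$\eta+(-v)\in Z_{W_6}(b)$. If this character is one of the $\xi_i$, then
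$|\eta(u)|=|u(\chi)|$, and $g_E$ decays exponentially by
\eqref{eq: close roots}. Otherwise we have $|\eta(u)|<1$, and $g_E$ again
decays exponentially. This proves the claim.

On the other hand, we have $\lambda_{W_4}((x_\nu)_\eps)\ge0$ for every $\nu$.
Indeed, let $c_\nu>0$ be the least distance between the $d+1$ values of $h$.
For any $d$ numbers, one of these values has distance at least $c_\nu$ from
all of them. At the corresponding character, we get $|g_E|\ge c_\nu^d$. Since
$(x_\nu)_\eps\to y_\eps$, this contradicts Theorem
\ref{thm: semicontinuity}(ii).

Steps 2 and 3 give Definition \ref{def: branch}(iii) after shrinking $V$.
\end{proof}

\begin{cor}\label{cor: neighbourhood}
In the situation of Proposition \ref{prop: branch}, the set $\NN$ is a
neighbourhood of $\chi$ in $Z_{W'}$ for every compact $W'\supset W$.
\end{cor}

\begin{proof}
Let $\NN'$ be a branch of $Z_{W'}$ at $\chi$. Over a small neighbourhood of
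$y$, we have $\NN\subset\NN'$ by properness and by Definition
\ref{def: branch}(i). Both branches have $d$ characters over each geometric
point, so they agree there.
\end{proof}

\subsection{Analyticity}

Let $K'$ be the completion of the perfect closure of $K$. We note that $K'=K$
in characteristic $0$. Base change to $K'$ affects neither the topological
spaces nor the geometric points.

We will use Bartenwerfer's theorem on metric cohomology \cite{Bar78}, see also
\cite{KST}. It states that a smooth strictly affinoid space has a constant
$c\ge1$ with the following property: every \v Cech $1$-cocycle of $\OO$ of
supremum norm at most $\eta$, for any finite affinoid covering, is after
refinement the coboundary of a cochain of supremum norm at most $c\eta$.

\begin{prop}\label{prop: analytic}
In the situation of Proposition \ref{prop: branch}, we can shrink $V$ so that
there is a homomorphism $\rho\colon R\to\OO(U_{K'})$ of $K[z]$-algebras with
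$\rho(h)(u)=\sigma(u)(h)$ for all $h\in R$ and all geometric points $u$ of
$U$.
\end{prop}

\begin{proof}
Let $W\Subset W'$. The space $U$ has a single point above $y$. By Corollary
\ref{cor: neighbourhood}, this point has strictly affinoid neighbourhoods
$U_0\Subset U_1$ such that $\sigma(U_1)$ lies in the interior of $\NN$ in
$Z_{W'}$. It is enough to prove that $H(u)=\sigma(u)(h)$ is analytic on
$(U_0)_{K'}$ for every $h\in R$. In the following, $q$ denotes a power of the
characteristic exponent of $K$.

We first show that $H$ is a uniform limit on $U_1$ of functions $F^{1/q}$ with
$F\in\OO(U_1)$. Let $\eta>0$ and $x\in U_1$. The value of $H$ at a geometric
point above $x$ is Galois invariant, and so it lies in the completed perfect
closure of $\HH(x)$ \cite{Ax}. Hence $|H-F^{1/q}|<\eta$ holds at $x$ for some
$q$ and some $F$ which is analytic near $x$. By \ref{art: chart}, this
inequality holds near $x$. We obtain a finite affinoid covering of $U_1$, a
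common $q$, and functions $F_i$ on its members with $|H-F_i^{1/q}|<\eta$. The
cocycle $(F_i-F_j)$ has norm at most $\eta^q$.

In characteristic $0$, Bartenwerfer's theorem gives $F\in\OO(U_1)$ with
$|H-F|\le c\eta$. Since $c$ does not depend on $\eta$, the function $H$ is
analytic, and the proof is complete in this case.

In characteristic $p$, Tate's acyclicity theorem and the open mapping theorem
give a similar constant $c$ for the chosen covering. We may raise the $F_i$ to
a high $p$-power without changing the covering, and so we may assume
$c^{1/q}\le2$. This gives $F\in\OO(U_1)$ with $|H-F^{1/q}|\le2\eta$.

It remains to remove the roots, and for this we work over $K'$. By Lemma
\ref{lem: Taylor} and compactness, there is $\eps>0$ such that, for every
geometric point $u$ of $U_0$ and all $|v|\le\eps$, the translate $u+v$ is
defined in $U_1$ and $\sigma(u)+v$ lies above $\NN$. For small $\eps$, the
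values of $f$ and $T$ change by less than $\delta$. So
$\sigma(u+v)=\sigma(u)+v$, and $H(u+v)$ is a convergent power series in $v$.

As the $z_i$ are \'etale coordinates and $K'$ is perfect, we can write
$F=\sum z^\alpha F_\alpha^q$, where $\alpha\in\{0,\dots,q-1\}^n$ and the
$F_\alpha$ are analytic on $(U_1)_{K'}$. The differential operator
\[
\Pi(G)=\partial_{(q-1,\dots,q-1)}\bigl((z_1\cdots z_n)^{q-1}G\bigr)
\]
is linear over the $q$-th powers. It fixes $1$ and kills $z^\alpha$ for the
other exponents $\alpha$ above. Hence $\Pi(F-H^q)=(F_0-H)^q$ on the polydisc
of radius $\eps$ around $u$. Cauchy's inequality gives
\[
|F_0(u)-H(u)|\le\eps^{-n}\sup_{U_1}|F^{1/q}-H|\le2\eps^{-n}\eta.
\]
So $H$ is a uniform limit of analytic functions on $(U_0)_{K'}$.
\end{proof}

\section{Envelopes of holomorphy}\label{sec: envelopes}

We now glue the charts. We treat the affine space first and then reduce the
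general case to it.

\subsection{Riemann domains over the affine space}\label{subsec: affine case}

A \emph{chart at $\chi\in Z$} is a pair $(U,\rho)$ as in Proposition
\ref{prop: analytic}. More generally, we consider pairs $(U',\rho')$, where
$U'$ is \'etale over $\A^n$ and $\rho'\colon R\to\OO(U'_{K'})$ is a
homomorphism of $K[z]$-algebras. We call such a pair \emph{admissible} if,
locally on $U'$, there is a compact $W\subset X$ with $|\rho'(h)|\le\|h\|_W$
for all $h\in R$. An admissible pair defines a map $\sigma'\colon U'\to Z$.
Charts are admissible, and so is $X$ itself.

\begin{lem}\label{lem: transition}
Let $(U',\rho')$ be admissible, let $u'\in U'$, and let $(U,\rho)$ be a chart
at $\sigma'(u')$. Then there is an \'etale morphism $j$ over $\A^n$ from a
neighbourhood of $u'$ to $U$ such that $\rho'=j^*\circ\rho$ on this
neighbourhood.
\end{lem}

\begin{proof}
By Corollary \ref{cor: neighbourhood}, we may assume $\sigma'(U')\subset\NN$.
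On the finite \'etale cover $U'\times_{\A^n}U$ of $U'$, the condition
$|\rho'(f)-T|<\delta$ defines an open and closed subset. It has degree one
over $U'$, so it is the graph of a morphism $j$. The identity
$\rho'=j^*\circ\rho$ holds at all geometric points by Definition
\ref{def: branch}(iii), and the spaces are reduced.
\end{proof}

\begin{prop}\label{prop: affine envelope}
The spectrum $Z$ underlies a Stein Riemann domain $\widetilde X$ over $\A^n$.
Evaluation defines an \'etale morphism $\iota\colon X\to\widetilde X$, and
$\iota^*\colon\OO(\widetilde X)\to R$ is bijective.
\end{prop}

\begin{proof}
If $(U',\rho')$ is itself a chart, then the morphism $j$ in Lemma
\ref{lem: transition} is injective on geometric points and hence an open
immersion. Given two charts and a common point of their images, we compare
both with a chart at this point. This shows that their overlap is open in both
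and that the transition map is an isomorphism. So the charts glue to a space
$\widetilde X$ which is \'etale over $\A^n$ and has underlying set $Z$. We get
a homomorphism $\rho\colon R\to\OO(\widetilde X_{K'})$. The continuous
functions $|\rho(h)|$ separate points, so $\widetilde X$ is Hausdorff and
hence separated. By Lemma \ref{lem: transition}, evaluation is an \'etale
morphism $\iota\colon X\to\widetilde X$ with $\iota^*\rho(h)=h$.

By \ref{art: chart} and Corollary \ref{cor: neighbourhood}, the inclusion
$Z_W\to\widetilde X$ is continuous for every $W$. So $Z_W$ is compact in
$\widetilde X$, and $\widetilde X$ is $\sigma$-compact.

Every connected component $C$ of $\widetilde X$ meets $\iota(X)$. Indeed,
choose $W$ such that $C\cap Z_W$ is non-empty. This set is open and closed in
$Z_W$, so it corresponds to a non-zero idempotent of $B_W$. The norm of $B_W$
is the supremum over $\iota(W)$, and hence $C$ meets $\iota(W)$.

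Next, we show that $\rho(h)$ is defined over $K$. On a connected affinoid
neighbourhood $V$ in $\widetilde X$, we write $\rho(h)=\sum_{i\ge0}h_ic_i$
with $h_i\in\OO(V)$. Here $(c_i)$ is a topological basis of a closed
$K$-subspace of $K'$ of countable type, and $c_0=1$. By the identity theorem,
if the $h_i$ with $i>0$ vanish on a non-empty open subset of $V$, then they
vanish on $V$. So the set of points near which $\rho(h)$ is defined over $K$
is open and closed. It contains $\iota(X)$, as $\iota$ is open. Hence it is
all of $\widetilde X$.

It follows that $\iota^*$ is surjective and that $\widetilde X$ is
holomorphically separable. The map $\iota^*$ is injective by the identity
theorem, since the open set $\iota(X)$ meets every component. Finally, a
compact subset of $\widetilde X$ is covered by finitely many charts and so
lies in some $Z_W$. Its holomorphic hull is closed and, by the definition of
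$Z_W$, contained in $Z_W$. Hence $\widetilde X$ is holomorphically convex.
\end{proof}

\subsection{Riemann domains over smooth Stein spaces}

From now on, $Y$ is a smooth Stein space of pure dimension. We use the normal
bundle in the same way as Docquier and Grauert \cite{DG}.

\begin{thm}\label{thm: envelope}
Let $X$ be a Riemann domain over $Y$. Then there are a Stein Riemann domain
$\widetilde X$ over $Y$ and a $Y$-morphism $\iota\colon X\to\widetilde X$ such
that $\iota^*\colon\OO(\widetilde X)\to\OO(X)$ is an isomorphism of Fr\'echet
algebras. The image of $\iota$ meets every connected component of
$\widetilde X$. Every morphism from $X$ to a Stein space factors uniquely
through $\iota$.
\end{thm}

\begin{proof}
By L\"utkebohmert's embedding theorem \cite[Theorem 4.25]{Lut73}, we may view
$Y$ as a closed subspace of some $\A^N$. By Kiehl's Theorem B, the tangent
bundle of $Y$ has a complement $E$ in the trivial bundle $Y\times\A^N$. The
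morphism $E\to\A^N$ given by $(y,v)\mapsto y+v$ is \'etale on the complement
$E^0$ of a closed analytic subset, and $E^0$ contains the zero section. So
$X'=X\times_YE^0$ is a Riemann domain over $\A^N$ which has $X$ as a retract.

Let $\widetilde{X'}$ be given by Proposition \ref{prop: affine envelope}. Its
closed subspace $\widetilde{X'}\times_{\A^N}Y$ is a Stein Riemann domain over
$Y$, and the zero section gives a $Y$-morphism $\iota$ from $X$ to it. We let
$\widetilde X$ be the union of the connected components which meet $\iota(X)$.
Then $\widetilde X$ is Stein and $\iota^*$ is injective. Every function on $X$
can be pulled back to $X'$, extended to $\widetilde{X'}$ and restricted to
$\widetilde X$. So $\iota^*$ is bijective, and it is a homeomorphism by the
open mapping theorem. The last claim follows from \S\ref{subsec: notation}.
\end{proof}

The universal property determines $\widetilde X$ up to unique isomorphism. We
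call $\widetilde X$ the \emph{envelope of holomorphy} of $X$.

\begin{cor}\label{cor: convex}
Let $X$ be a Riemann domain over $Y$.
\begin{enumerate}
\item If $\OO(X)$ separates the geometric points of $X$, then $X$ is an open
subset of $\widetilde X$.
\item If $X$ is holomorphically convex, then $X$ is Stein.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), the \'etale morphism $\iota$ is injective on geometric points and
hence an open immersion.

For (ii), let $C\subset\widetilde X$ be compact. Since $\iota^*$ is a
homeomorphism and the supremum seminorms are power-multiplicative, there is a
compact $W\subset X$ with $\|h\|_C\le\|\iota^*h\|_W$ for all $h$. So
$\iota^{-1}(C)$ is a closed subset of the holomorphic hull of $W$, and it is
compact. Thus $\iota$ is proper and \'etale, and hence finite. The map of
coherent sheaves $\OO_{\widetilde X}\to\iota_*\OO_X$ is bijective on global
sections. By Kiehl's theorems, it is an isomorphism, and so is $\iota$.
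\end{proof}

\subsection{The theorem of Cartan and Thullen}

Over $\C$, \'etale morphisms are local isomorphisms. Over $K$, they may
involve extensions of the completed residue fields, and the following
definition allows for this.

\begin{definition}\label{def: domain of holomorphy}
An open subset $U$ of $Y$ is a \emph{domain of holomorphy} if it has the
following property. Let $\varphi\colon V\to Y$ be a connected Riemann domain,
and let $V_0$ be a non-empty open subset of $\varphi^{-1}(U)$. If
$\varphi^*h|_{V_0}$ extends to $V$ for every $h\in\OO(U)$, then
$\varphi(V)\subset U$.
\end{definition}

\begin{thm}\label{thm: Cartan-Thullen}
A $\sigma$-compact open subset $U$ of $Y$ is a domain of holomorphy if and
only if it is Stein.
\end{thm}

\begin{proof}
Let $U$ be a domain of holomorphy. We apply Definition
\ref{def: domain of holomorphy} to each connected component $V$ of the
envelope $\widetilde U$, with $V_0=V\cap\iota(U)$. It follows that
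$\widetilde U\to Y$ factors through $U$. Then $\iota$ is a section of the
separated \'etale morphism $\widetilde U\to U$, so it is an open and closed
immersion. Since its image meets every component, it is an isomorphism. Hence
$U$ is Stein.

Conversely, let $U$ be Stein, and let $\varphi$, $V$ and $V_0$ be as in
Definition \ref{def: domain of holomorphy}. By the identity theorem, extension
from $V_0$ defines a homomorphism $\OO(U)\to\OO(V)$ with closed graph. It is
therefore continuous, and it comes from a morphism $\psi\colon V\to U$. The
morphisms $\varphi$ and $\psi$ induce the same homomorphism
$\OO(Y)\to\OO(V)$. As $Y$ is Stein, they are equal, and so
$\varphi(V)\subset U$.
\end{proof}

\begin{thebibliography}{GJKM19}

\bibitem[Ax70]{Ax} J.~Ax, \emph{Zeros of polynomials over local fields -- the
Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Bar71]{Bar71} W.~Bartenwerfer, \emph{Der allgemeine
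Kontinuit\"atssatz f\"ur $k$-meromorphe Funktionen im Dizylinder}, Math. Ann.
\textbf{191} (1971), 196--234.

\bibitem[Bar78]{Bar78} W.~Bartenwerfer, \emph{Die erste ``metrische''
Kohomologiegruppe glatter affinoider R\"aume}, Indag. Math. \textbf{40}
(1978), 1--14.

\bibitem[Ber90]{Ber90} V.~G.~Berkovich, \emph{Spectral theory and analytic
geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math.
Soc., 1990.

\bibitem[Ber93]{Ber93} V.~G.~Berkovich, \emph{\'Etale cohomology for
non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993),
5--161.

\bibitem[Bie25]{Bie} T.~Biesbrouck, \emph{An algebraic characterisation of
non-Archimedean Stein spaces}, arXiv:2512.01871.

\bibitem[Bis63]{Bis} E.~Bishop, \emph{Holomorphic completions, analytic
continuation, and the interpolation of semi-norms}, Ann. of Math. (2)
\textbf{78} (1963), 468--500.

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c t\u a and K.~E.~Smith,
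\emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J.
\textbf{57} (2008), 43--61.

\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert,
\emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[BFJ16]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Singular
semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom.
\textbf{25} (2016), 77--139.

\bibitem[CT32]{CT} H.~Cartan and P.~Thullen, \emph{Zur Theorie der
Singularit\"aten der Funktionen mehrerer komplexen Ver\"anderlichen}, Math.
Ann. \textbf{106} (1932), 617--647.

\bibitem[Dem92]{Dem} J.-P.~Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992),
361--409.

\bibitem[DG60]{DG} F.~Docquier and H.~Grauert, \emph{Levisches Problem und
Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann.
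\textbf{140} (1960), 94--123.

\bibitem[Gon74]{Gon} A.~A.~Gonchar, \emph{A local condition for the
single-valuedness of analytic functions of several variables}, Mat. Sb.
\textbf{93} (1974), 296--313.

\bibitem[GJKM19]{GJKM} W.~Gubler, P.~Jell, K.~K\"unnemann and F.~Martin,
\emph{Continuity of plurisubharmonic envelopes in non-archimedean geometry and
test ideals}, Ann. Inst. Fourier \textbf{69} (2019), 2331--2376.

\bibitem[KST20]{KST} M.~Kerz, S.~Saito and G.~Tamme, \emph{Towards a
non-archimedean analytic analog of the Bass--Quillen conjecture}, J. Inst.
Math. Jussieu \textbf{19} (2020), 1931--1946.

\bibitem[Kie67]{Kie} R.~Kiehl, \emph{Theorem A und Theorem B in der
nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967),
256--273.

\bibitem[Liu90]{Liu} Q.~Liu, \emph{Sur les espaces de Stein quasi-compacts en
g\'eom\'etrie rigide}, Tohoku Math. J. (2) \textbf{42} (1990), 289--306.

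\bibitem[L\"ut73]{Lut73} W.~L\"utkebohmert, \emph{Steinsche R\"aume in der
nichtarchimedischen Funktionentheorie}, Schr. Math. Inst. Univ. M\"unster (2)
\textbf{6} (1973).

\bibitem[L\"ut76]{Lut76} W.~L\"utkebohmert, \emph{Fortsetzbarkeit
$k$-meromorpher Funktionen}, Math. Ann. \textbf{220} (1976), 273--284.

\bibitem[MP21]{MP} M.~Maculan and J.~Poineau, \emph{Notions of Stein spaces in
non-Archimedean geometry}, J. Algebraic Geom. \textbf{30} (2021), 287--330.

\bibitem[Oka53]{Oka} K.~Oka, \emph{Sur les fonctions analytiques de plusieurs
variables IX. Domaines finis sans point critique int\'erieur}, Japan. J. Math.
\textbf{23} (1953), 97--155.

\bibitem[Poi13]{Poi} J.~Poineau, \emph{Les espaces de Berkovich sont
ang\'eliques}, Bull. Soc. Math. France \textbf{141} (2013), 267--297.

\bibitem[Rob56]{Rob} A.~Robinson, \emph{Complete theories}, North-Holland,
1956.

\bibitem[Ros63]{Ros} H.~Rossi, \emph{On envelopes of holomorphy}, Comm. Pure
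Appl. Math. \textbf{16} (1963), 9--17.

\bibitem[Sch12]{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES
\textbf{116} (2012), 245--313.

\bibitem[Ste17]{Ste} M.~Stevenson, \emph{A non-Archimedean Ohsawa--Takegoshi
extension theorem}, arXiv:1701.04839.

\bibitem[Wu26]{Wu} L.~Wu, \emph{On the local theory of non-archimedean psh
functions}, arXiv:2609.27610.

\end{thebibliography}

\end{document}
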